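\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\connect}{\xleftrightarrow}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e_1}
\newcommand{\osc}{\operatorname{osc}}

\title{Exact asymptotics of the restricted two-point function for high-dimensional Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
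We study critical bond percolation on $\Z^d$, $d>6$, assuming only that the two-point function is comparable to $\|x-y\|^{2-d}$. We find the first-order asymptotics of the half-space two-point function, uniformly up to the boundary and with a power-law error. This sharpens the up-to-constant estimate of Panis and Schapira. We prove the same result in every non-tangentially accessible domain. In particular, we obtain matching upper and lower bounds for every pair of points of a box.
\end{abstract}

\section{Introduction}

Fix an integer $L\ge1$, and join distinct $x,y\in\Z^d$ by an edge, written $x\sim y$, when $\|x-y\|_1\le L$. This is the nearest-neighbour model if $L=1$, and a spread-out model otherwise. Under $\mathbb P_p$, edges are open independently with probability $p$. We write $p_c$ for the critical point and set $\mathbb P=\mathbb P_{p_c}$. The two-point function restricted to $\Lambda\subset\Z^d$ is
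\[
\tau_\Lambda(x,y):=\mathbb P[x\connect{\Lambda\:}y],
\]
the probability that some open path inside $\Lambda$ joins $x$ to $y$. It vanishes unless $x,y\in\Lambda$. We put $\tau=\tau_{\Z^d}$. With $\|\cdot\|$ the Euclidean norm and $\langle z\rangle=1+\|z\|$, our standing hypothesis is that $d>6$ and
\begin{equation}\tag{$*$}\label{star}
\tau(x,y)\asymp\langle x-y\rangle^{2-d}.
\end{equation}
It is known to hold when $L=1$ and $d\ge11$ \cite{Har08,FH17}, and when $d>6$ and $L$ is large \cite{HHS03,DP25}.

Let $\mathbb H=\{x\in\Z^d:x_1\ge0\}$. The order of $\tau_{\mathbb H}$ was identified in several regimes in \cite{CH20,CHS23}. Panis and Schapira then covered all regimes, as conjectured in \cite{HMS23}.

\begin{Prop}[\cite{PS25}]\label{prop:PS}
Let $d>6$ and assume \eqref{star}. Uniformly in $x,y\in\mathbb H$,
\[
\tau_{\mathbb H}(x,y)\asymp\frac{(1+\min(x_1,\|x-y\|))\,(1+\min(y_1,\|x-y\|))}{\langle x-y\rangle^d}.
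\]
\end{Prop}

Two questions remain: whether $\asymp$ can be replaced by an asymptotic equivalence, and what happens in other sets. One expects $\tau_\Lambda$ to behave like a Green function with killing outside $\Lambda$. As recorded in \cite{PS26}, the half-space was the only proper subset with a complete estimate. For boxes, partial estimates can be found in \cite{CH20} and \cite[Appendix~A]{GHL26}. We address both questions under \eqref{star} alone, and begin with the half-space. Write $\bar y=(-2-y_1,y_2,\dots,y_d)$.

\begin{Thm}\label{thm:half}
Let $d>6$ and assume \eqref{star}. There are $A,\delta>0$ and positive numbers $\theta(k)=1+O((k+1)^{-\delta})$, $k\ge0$, such that, uniformly in distinct $x,y\in\mathbb H$,
\[
\tau_{\mathbb H}(x,y)=A\,\theta(x_1)\theta(y_1)\Big(\frac1{\|x-y\|^{d-2}}-\frac1{\|x-\bar y\|^{d-2}}\Big)\Big(1+O\big(\|x-y\|^{-\delta}\big)\Big).
\]
\end{Thm}

For instance, $\tau_{\mathbb H}(0,y)\sim2(d-2)A\theta(0)^2\|y\|^{-d}$ as $y\to\infty$ along the boundary. To state the general result, let $\Omega\subset\R^d$ be a non-empty open set and let $\dd(z)$ be the distance from $z$ to $\R^d\setminus\Omega$. Let $G$ be the Dirichlet Green function of $\Omega$, normalised so that $G(x,y)=\|x-y\|^{2-d}$ when $\Omega=\R^d$.

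\begin{Def}\label{def:dom}
Let $K\ge1$ and $D\subset\Z^d$. We call $(\Omega,D)$ a \emph{$K$-domain} if the following hold.
\begin{enumerate}
\item[$(i)$] Any $z,z'\in\Omega$ are joined by a curve in $\Omega$ of length at most $K\|z-z'\|$, such that for each point $\zeta$ of the curve, one of the two sub-arcs ending at $\zeta$ has length at most $K\dd(\zeta)$.
\item[$(ii)$] For $b\in\partial\Omega$ and $t>0$, the ball of centre $b$ and radius $t$ contains a ball of radius $t/K$ disjoint from $\Omega$.
\item[$(iii)$] One has $\{x\in\Z^d:\dd(x)\ge K\}\subset D\subset\{x\in\Z^d:\dd(x)\ge1/K\}$, and any $x,y\in D$ are joined by a path in $D$ with at most $K\|x-y\|$ edges.
\end{enumerate}
\end{Def}

Conditions $(i)$ and $(ii)$ say that $\Omega$ is non-tangentially accessible in the sense of \cite{JK82}, at all scales. Condition $(iii)$ says that $D$ is a reasonable discretisation of $\Omega$. Examples of such $D$ are $\Z^d$, $\mathbb H$, orthants, boxes $\{-n,\dots,n\}^d$ (with $K$ independent of $n$), and the sets $\{x_1\ge f(x_2,\dots,x_d)+1\}$ with $f$ Lipschitz. The last family includes tilted half-spaces and circular cones.

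\begin{Thm}\label{thm:main}
Let $d>6$ and assume \eqref{star}. There is $A=A(d,L)>0$, and for every $K$ there are $c,C,\delta>0$, with the following property. For every $K$-domain $(\Omega,D)$ there is a function $\theta:D\to[c,C]$ with $|\theta(x)-1|\le C\dd(x)^{-\delta}$ such that, for all distinct $x,y\in D$,
\[
\Big|\frac{\tau_D(x,y)}{A\,\theta(x)\theta(y)\,G(x,y)}-1\Big|\le\frac C{\|x-y\|^{\delta}}
\qquad\text{and}\qquad c\,G(x,y)\le\tau_D(x,y)\le C\,G(x,y).
\]
\end{Thm}

Theorem~\ref{thm:half} is the case $\Omega=\{z_1>-1\}$, $D=\mathbb H$. There, $\theta(x)$ depends only on $x_1$, because $A\theta(x)$ is the limit of $\tau_{\mathbb H}(x,x+n\e)/G(x,x+n\e)$ as $n\to\infty$, where $\e=(1,0,\dots,0)$.

\begin{Rem}
$(1)$ For $\Omega=\R^d$, the theorem says that \eqref{star} implies $\tau(0,x)=A\|x\|^{2-d}(1+O(\|x\|^{-\delta}))$. Such asymptotics classically come from the lace expansion, and they are taken as a hypothesis in the non-perturbative results of \cite{BRH26}. Sharp whole-space estimates have also been obtained without a small parameter by Blanc-Renaudie \cite{BR26}. This special case may overlap with that work, and we claim no priority for it. We prove it here because we need it under \eqref{star}.

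$(2)$ A comparison with the killed random walk cannot hold in arbitrary sets. If $L=1$ and $D=\Z\e$, then $\tau_D(0,n\e)=p_c^n\ge(2d-1)^{-n}$. The Green function of the walk killed outside $D$ is of order $(d+\sqrt{d^2-1})^{-n}$, which is exponentially smaller.

$(3)$ We do not determine the best exponent $\delta$.
\end{Rem}

We record two consequences, proved at the end of Section~\ref{sec:main}.

\begin{Coro}\label{cor:box}
Let $d>6$ and assume \eqref{star}. Let $\Lambda_n=\{-n,\dots,n\}^d$ and $a_i(x)=n+1-|x_i|$. Uniformly in $n$ and in distinct $x,y\in\Lambda_n$,
\[
\tau_{\Lambda_n}(x,y)\asymp\frac1{\|x-y\|^{d-2}}\prod_{i=1}^d\min\Big(1,\frac{a_i(x)}{\|x-y\|}\Big)\min\Big(1,\frac{a_i(y)}{\|x-y\|}\Big).
\]
In particular, a corner is connected in $\Lambda_n$ to the centre with probability of order $n^{2-2d}$, and to the opposite corner with probability of order $n^{2-3d}$.
\end{Coro}

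For $S\ni0$, set $\varphi_{p_c}(S)=p_c\sum_{u\in S,\,w\notin S,\,u\sim w}\tau_S(0,u)$. This counts the pioneers of $S$ in expectation; see \cite{AS26} for recent work on their number. The sequence $\varphi_{p_c}(\mathbb H-n\e)$ was shown to be bounded in \cite{HMS23,PS25}.

\begin{Coro}\label{cor:pioneers}
Let $d>6$ and assume \eqref{star}. Let $k_j$ be the number of neighbours of $j\e$ outside $\mathbb H$. Then
\[
\varphi_{p_c}(\mathbb H-n\e)=p_cA(d-2)|\mathbb S^{d-1}|\sum_{j=0}^{L-1}k_j(j+1)\theta(j)+O(n^{-\delta}).
\]
\end{Coro}

\paragraph{Strategy and related ideas.} We build the critical configuration by sprinkling a slightly subcritical one, and we follow a long connection from one sprinkled edge to the next. This gives a positive kernel acting on pairs made of a point and a small obstacle around it. We prove a weak Harnack inequality for this kernel, and deduce that it forgets the obstacle at a polynomial rate. Hence $\tau_D(\cdot,y)$ is almost harmonic, and classical potential theory finishes the proof.

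Qualitative loss-of-memory statements for critical clusters appear in \cite{CCHS25,ASS25,BRH26}. Slightly subcritical clusters serve as building blocks in \cite{BN25}, and Markovian or random-walk descriptions of the two-point function are developed in \cite{BR26,DMPS26}. The use of the open triangle in Lemma~\ref{lem:harnack} goes back to Aizenman and Newman \cite{AN84}. The passage from a weak Harnack inequality to decay of oscillations is the usual one from elliptic regularity theory.

\paragraph{Notations.} We write $f\lesssim g$ or $f=O(g)$ when $|f|\le Cg$. Constants and exponents depend only on $d$, $L$ and $K$, unless stated otherwise. The symbol $O(N^{-\infty})$ denotes a quantity that is $O(N^{-k})$ for every $k$. The closed Euclidean ball of centre $z$ and radius $t$ is $B_t(z)$, and $B_t=B_t(0)$. A ball used as a set of vertices is implicitly intersected with $\Z^d$.

\paragraph{Percolation inputs.} We use the FKG and BK inequalities \cite{Gri99}. The latter gives, for any $W$ and at any value of $p$,
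\begin{equation}\label{eq:via}
0\le\tau_\Lambda(x,y)-\tau_{\Lambda\setminus W}(x,y)\le\sum_{a\in W}\tau_\Lambda(x,a)\tau_\Lambda(a,y).
\end{equation}
We also use the tree-graph inequality \cite{AN84}. It bounds the probability that $k+1$ given points are connected in $\Lambda$ by a sum over the $(2k-3)!!$ binary trees having these points as leaves. Each edge of the tree carries a factor $\tau_\Lambda$, and the internal vertices are summed over. By \eqref{star}, the convolution powers of $\tau$ satisfy $\tau^{*2}(x)\lesssim\langle x\rangle^{4-d}$ and $\tau^{*3}(x)\lesssim\langle x\rangle^{6-d}$. The only other percolation input is the following.

\begin{Prop}[{\cite[Theorems~1.4 and~1.8]{PS26}}]\label{prop:input}
Let $d>6$ and assume \eqref{star}. Then $\varphi_{p_c}(S)\lesssim1$ uniformly in $S\ni0$. Moreover, for $p<p_c$ close enough to $p_c$ and all $x$,
\[
\langle x\rangle^{2-d}e^{-C\sqrt{p_c-p}\,\|x\|}\lesssim\mathbb P_p[0\connect{}x]\lesssim\langle x\rangle^{2-d}e^{-c\sqrt{p_c-p}\,\|x\|}.
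\]
\end{Prop}
The last upper bound is originally from \cite{HMS23}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on $d>6$, \eqref{star} holds, and $(\Omega,D)$ is a $K$-domain. Put $n_\Omega=\operatorname{diam}(\Omega)/8\in(0,\infty]$ and
\[
\cG_x(t)=\sup\{G(x,z):z\in\Omega,\ \|z-x\|\ge t\},\qquad M_x(t)=\sup\{\tau_D(x,z):z\in D,\ \|z-x\|\ge t\}.
\]
We need some classical facts about $G$. They are standard consequences of Harnack chains, the boundary H\"older estimate, the Carleson estimate, and the boundary Harnack principle in its H\"older form. See \cite{JK82,Aik01}, and \cite{KT99} for unbounded domains. In a half-space they can be read off the explicit formula for $G$.

\begin{Prop}\label{prop:green}
There are $\alpha\in(0,1)$, $\gamma\ge1$ and $c>0$ such that, for $x,y,y',w\in\Omega$ and $0<s\le t\le n_\Omega$:
\begin{enumerate}
\item[\textup{(G1)}] $\min(1,\dd(x)/t)^\gamma\lesssim t^{d-2}\cG_x(t)\lesssim\min(1,\dd(x)/t)^\alpha$, and $\cG_x(s)\lesssim(t/s)^\gamma\cG_x(t)$.
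\item[\textup{(G2)}] If $t/2\le\|x-y\|\le10t$, then $G(x,y)\asymp t^{d-2}\cG_x(t)\cG_y(t)$.
\item[\textup{(G3)}] If $\|w-x\|\le s\le ct$ and $\|y-x\|,\|y'-x\|\ge t$, then
$\dfrac{G(w,y)}{G(x,y)}=\dfrac{G(w,y')}{G(x,y')}\big(1+O((s/t)^\alpha)\big)$.
\end{enumerate}
\end{Prop}

By Definition~\ref{def:dom}, there is a constant $t_0$ such that, for $x\in D$ and $t_0\le t\le n_\Omega$, we may fix $x_t\in D$ with $t\le\|x_t-x\|\le2t$ and $\dd(x_t)\gtrsim t$. Then (G1) and (G2) give
\begin{equation}\label{eq:Gfacts}
G(x,x_t)\asymp\cG_x(t),\qquad\text{and}\qquad G(z,y)\lesssim\dd(z)^\alpha\|z-y\|^{2-d-\alpha}\quad(z,y\in\Omega).
\end{equation}

The theorem follows from two propositions, proved in Sections~\ref{sec:add} and~\ref{sec:dec} respectively. The first has an additive error, so it says little near the boundary.

\begin{Prop}\label{prop:add}
There are $A=A(d,L)>0$ and $\delta_0>0$ such that, for all distinct $x,y\in D$,
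\[
|\tau_D(x,y)-AG(x,y)|\lesssim\|x-y\|^{2-d-\delta_0}.
\]
\end{Prop}

The second replaces a starting point $x$, however close to the boundary, by a superposition of starting points. The weights do not depend on the target.

\begin{Prop}\label{prop:dec}
There is $\delta_0>0$ such that the following holds for $N$ large. Let $\lambda=(\log N)^2$, $N^{9/10}\le r\le N/\lambda^2$, $x\in D$, and $\Sigma=\lambda^dr^{d-2}M_x(r)$. There is a function $Q\ge0$ on $D\cap B_{2\lambda r}(x)$ with $\sum_wQ(w)\lesssim\Sigma$ such that, for every $y\in D$ with $\|y-x\|\ge N$,
\[
\Big|\tau_D(x,y)-\sum_wQ(w)\tau_D(w,y)\Big|\lesssim\Sigma\Big(N^{-\delta_0}\max_{w\in B_{N/2}(x)}\tau_D(w,y)+\max_{\substack{w\in B_{N/2}(x)\\ \dd(w)\le2N^{3/4}}}\tau_D(w,y)\Big)+O(N^{-\infty}).
\]
\end{Prop}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
We take the same $\delta_0\le\alpha/4$ in both propositions. If $\|x-y\|$ is bounded, then $\tau_D(x,y)\asymp1\asymp G(x,y)$ by $(iii)$, (G1) and (G2). So we may assume that $n_\Omega\ge n_0$ for a large constant $n_0$ (otherwise take $\theta\equiv1$), and it suffices to prove the first estimate of the theorem for $\|x-y\|\ge8n_0$.

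\medskip\noindent\emph{Step 1: a polynomial lower bound.} Let $\beta=\delta_0/(2\gamma)$ and $s=t^{1-\beta}$, with $t\le n_\Omega$ large. By (G1) and (G2), $G(x_s,x_t)\gtrsim t^{2-d-\delta_0/2}$. Proposition~\ref{prop:add} then gives $\tau_D(x_s,x_t)\ge t^{-d}$. We iterate this down to a bounded scale, where we use $(iii)$. By FKG, with $C_0=d/\beta$,
\begin{equation}\label{eq:poly}
M_x(t)\ge\tau_D(x,x_t)\gtrsim t^{-C_0}\qquad(t_0\le t\le n_\Omega).
\end{equation}

\medskip\noindent\emph{Step 2: an expansion with an unknown coefficient.} Take $N\le n_\Omega$, and $r,Q$ as in Proposition~\ref{prop:dec}. Set $\vartheta=A\sum_wQ(w)G(w,x_N)/G(x,x_N)$. By (G3), whenever $\|y-x\|\ge N$,
\begin{equation}\label{eq:QG}
A\sum_wQ(w)G(w,y)=\vartheta\,G(x,y)\big(1+O((\lambda r/N)^\alpha)\big).
\end{equation}
In Proposition~\ref{prop:dec}, the first maximum is $O(N^{2-d})$ by \eqref{star}. The second is $O(N^{2-d-\delta_0})$ by Proposition~\ref{prop:add} and \eqref{eq:Gfacts}. We replace $\tau_D(w,y)$ by $AG(w,y)$ using Proposition~\ref{prop:add}, and absorb $O(N^{-\infty})$ using \eqref{eq:poly}. With $\delta_1=\delta_0/2$, this gives, for $\|y-x\|\ge N$,
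\begin{equation}\label{eq:one}
\tau_D(x,y)=\vartheta\,G(x,y)\big(1+O((\lambda r/N)^\alpha)\big)+O\big(N^{-\delta_1}M_x(r)\big).
\end{equation}

\medskip\noindent\emph{Step 3: construction of $\theta$.} We choose $r$ and $N$ so that the last error is small compared with the main term. Let $n_0\le n\le n_\Omega$, $\beta_1=\delta_1/(4\gamma)$, and let $J\ge8C_0/\delta_1$ be a fixed integer. Consider the radii $s_j=n^{1-\beta_1+j\beta_1/J}$, $0\le j\le J$. Since $M_x(s_0)\le1$ and $M_x(s_J)\ge n^{-2C_0}$, some $j<J$ satisfies $M_x(s_{j+1})\ge n^{-\delta_1/4}M_x(s_j)$. We apply \eqref{eq:one} with $r=s_j$ and $N=s_{j+1}$, and call the resulting coefficient $\vartheta_n$. The last error is then $O(n^{-\delta_1/2}M_x(N))$. Taking the supremum over $y$ in \eqref{eq:one} and absorbing this error, we get
\[
M_x(N)\lesssim\vartheta_n\cG_x(N)\lesssim\vartheta_n\,n^{\delta_1/4}\cG_x(n).
\]
In particular $\vartheta_n>0$. As $r/N=n^{-\beta_1/J}$, there is $\delta_2\in(0,\delta_1/4]$ such that
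\[
|\tau_D(x,y)-\vartheta_nG(x,y)|\lesssim n^{-\delta_2}\vartheta_n\cG_x(n)\qquad(\|y-x\|\ge n).
\]
For $n\le n'\le\min(2n,n_\Omega)$, we use this for both $n$ and $n'$ at $y=x_{n'}$. By \eqref{eq:Gfacts} and (G1), $\vartheta_{n'}/\vartheta_n=1+O(n^{-\delta_2})$. These errors are summable over dyadic scales. So we may define $A\theta(x)$ as $\vartheta_{n_\Omega}$ if $\Omega$ is bounded, and as $\lim_n\vartheta_n$ otherwise. Then, for $n_0\le n\le n_\Omega$,
\begin{equation}\label{eq:two}
|\tau_D(x,y)-A\theta(x)G(x,y)|\lesssim n^{-\delta_2}\theta(x)\cG_x(n)\qquad(\|y-x\|\ge n).
\end{equation}
Take $y=x_n$ in \eqref{eq:two}. If $n_0\le n\le\dd(x)/4$, then $G(x,x_n)\asymp n^{2-d}$, and Proposition~\ref{prop:add} gives $\theta(x)=1+O(n^{-\delta_2})$. If $\dd(x)<4n_0$, the choice $n=n_0$ gives $\theta(x)\asymp1$. Thus $\theta$ has the required properties.

\medskip\noindent\emph{Step 4: both endpoints.} Let $n=\|x-y\|/8\in[n_0,n_\Omega]$. We now take $N=n$ and $r=n^{1-\delta_2/(4\gamma)}$, with the corresponding $Q$, $\Sigma$ and $\vartheta$. By \eqref{eq:two} and (G1),
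\[
M_x(r)\lesssim\cG_x(r)\lesssim n^{\delta_2/4}\cG_x(n),\qquad\Sigma\lesssim n^{d-2+\delta_2/2}\cG_x(n).
\]
Comparing \eqref{eq:one} and \eqref{eq:two} at the point $x_n$ shows that $\vartheta=A\theta(x)(1+O(n^{-\delta}))$ for some $\delta>0$.

Next, \eqref{eq:two} with $y$ in the role of $x$ gives, for $w\in D\cap B_{n/2}(x)$,
\[
\tau_D(w,y)=A\theta(y)G(w,y)+O\big(n^{-\delta_2}\cG_y(n)\big).
\]
By (G1) and (G2), $G(w,y)\lesssim\min(1,\dd(w)/n)^\alpha\cG_y(n)$. So the bracket in Proposition~\ref{prop:dec} is $O(n^{-\delta_2}\cG_y(n))$, and
\[
\tau_D(x,y)=A\theta(y)\sum_wQ(w)G(w,y)+O\big(\Sigma\,n^{-\delta_2}\cG_y(n)\big)+O(n^{-\infty}).
\]
Both errors are $O(n^{-\delta_2/2}G(x,y))$, by (G2) and the bound $G(x,y)\gtrsim n^{2-d-2\gamma}$. We conclude with \eqref{eq:QG} and the value of $\vartheta$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:box}}]
Take $\Omega=(-n-1,n+1)^d$. We may assume that $n$ is large and, by symmetry, that all $x_i\ge0$. The polynomial $H(z)=\prod_i(n+1-z_i)$ is positive and harmonic in $\Omega$, and vanishes on $\partial\Omega\cap B_n(x)$. For $t_0\le t\le cn$, the boundary Harnack principle gives
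\[
t^{d-2}\cG_x(t)\asymp H(x)/H(x_t)\asymp\prod_i\min(1,a_i(x)/t).
\]
By (G1), the two outer terms remain comparable for all $1/8\le t\le n_\Omega$. Now apply (G2) and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:pioneers}}]
One has $\varphi_{p_c}(\mathbb H-n\e)=p_c\sum_{j<L}k_j\sum_{x:x_1=j}\tau_{\mathbb H}(n\e,x)$. By Theorem~\ref{thm:half} and a Riemann sum approximation, the inner sum is $A\theta(j)(1+O(n^{-\delta}))$ times the integral of $G(n\e,\cdot)$ over the hyperplane $\{z_1=j\}$. For $n>j$, this integral equals $(d-2)|\mathbb S^{d-1}|(j+1)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:dec}}\label{sec:dec}

Throughout this section $N$ is large, and
\[
\lambda=(\log N)^2,\qquad\nu=e^{-(\log N)^{3/2}},\qquad\ell=N^{1/(10d)},\qquad\rho=\ell^{d+1}.
\]
A quantity is \emph{negligible} if it is $O(N^Ce^{-c\lambda})$. Negligible quantities are at most $\nu/N$, and $\nu=O(N^{-\infty})$.

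A \emph{scale} is a number $r\in[N^{1/2},N/\lambda^2]$. Given a scale, let $\varepsilon=r^{-2}$ and define $p_r$ by $p_c=p_r+(1-p_r)\varepsilon$. We write $\mathbb P_r$, $\mathbb E_r$ and $\sigma_\Lambda$ for the measure, the expectation and the restricted two-point function at $p_r$, and $\sigma=\sigma_{\Z^d}$. By Proposition~\ref{prop:input},
\begin{equation}\label{eq:sigma}
\langle x\rangle^{2-d}e^{-C\|x\|/r}\lesssim\sigma(0,x)\lesssim\langle x\rangle^{2-d}e^{-c\|x\|/r}.
\end{equation}
In particular, $\varepsilon\sum_x\|x\|^k\sigma(0,x)\lesssim r^k$ for $0\le k\le3$, and the part of this sum outside $B_{\lambda r/2}$ is negligible. Note also that $\varepsilon\rho^2$, $\varepsilon\ell^d$ and $\ell^d\rho^{6-d}$ are all at most $1/\ell$.

\subsection{A sprinkling identity}

The next lemma is a standard use of the tree-graph inequality; compare \cite{Aiz97} and \cite[Section~4]{ASS25}. For a finite non-empty set $S\subset\Z^d$, let $\mathcal E(S)=\sup_z\sum_{a\in S}\langle z-a\rangle^{4-d}$.

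\begin{Lem}\label{lem:tail}
The critical cluster $\cC(x)$ of any vertex satisfies $\mathbb P[|\cC(x)\cap S|\ge t\,\mathcal E(S)]\lesssim e^{-ct}$.
\end{Lem}

\begin{proof}
Let $\phi(z)=\sum_{a\in S}\langle z-a\rangle^{2-d}\le\mathcal E(S)$. One of $\|x-z\|$ and $\|z-a\|$ is at least $\|x-a\|/2$, so
\[
\sum_z\langle x-z\rangle^{2-d}\langle z-a\rangle^{2-d}\langle z-a'\rangle^{2-d}\lesssim\langle x-a\rangle^{2-d}\big(\langle x-a'\rangle^{4-d}+\langle a-a'\rangle^{4-d}\big).
\]
Summing over $a,a'\in S$ gives $\tau*\phi^2\lesssim\mathcal E(S)\phi$. We apply this at each internal vertex of the tree-graph bound, working from the leaves towards $x$. This yields $\mathbb E|\cC(x)\cap S|^k\le(2k-3)!!\,C^k\mathcal E(S)^{k-1}\phi(x)\le k!\,(2C\mathcal E(S))^k$, and the lemma follows.
\end{proof}

\begin{Lem}\label{lem:sprinkle}
Let $r$ be a scale, $\Lambda\subset\Z^d$ and $x\in\Z^d$. Let $E_0$ be either empty or the set of edges with an endpoint in $B_r(x)$. Let $\cC$ be the cluster of $x$ in $\Lambda$ when the edges of $E_0$ have parameter $p_c$ and the others have parameter $p_r$. Write $\sum^*$ for the sum over pairs $(u,w)$ with $u\in B_{\lambda r}(x)$, $u\sim w$ and $\{u,w\}\notin E_0$. If $y\notin B_{2\lambda r}(x)$ and $F=\tau_\Lambda(\cdot,y)$, then, up to a negligible term,
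\[
\Big|F(x)-\varepsilon\sum\nolimits^*\mathbb E\big[\one\{u\in\cC\}\,\tau_{\Lambda\setminus(\cC\cap B_\ell(u))}(w,y)\big]\Big|\lesssim\ell^{-1/2}\Big(\max_{B_{2\lambda r}(x)}F\Big)\,\varepsilon\sum\nolimits^*\mathbb P[u\in\cC].
\]
\end{Lem}

\begin{proof}
We obtain critical percolation by giving each edge outside $E_0$ an independent extra chance $\varepsilon$ to be open. Given $\cC$, the edges inside $\Lambda\setminus\cC$ are critical and independent, so we may read them from an independent critical configuration $\omega'$. Let $X$ be the number of pairs in $\sum^*$ such that $u\in\cC$ and $w$ is connected to $y$ by $\omega'$ in $\Lambda\setminus\cC$. On the event $\cC\subset B_{\lambda r}(x)$, the conditional probability that $x\connect{\Lambda\:}y$, given $\cC$ and $\omega'$, is exactly $1-(1-\varepsilon)^X$.

Let $\cC'$ be the cluster of $y$ in $\omega'$. We claim that the following hold outside an event of negligible probability:
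\begin{enumerate}
\item[$(a)$] $\cC\subset B_{\lambda r}(x)$;
\item[$(b)$] $|\cC\cap B_s(z)|\le\lambda s^4$ and $|\cC'\cap B_s(z)|\le\lambda s^4$ for all vertices $z\in B_N(x)$ and all dyadic $s\in[1,N]$;
\item[$(c)$] $X\le r^{3/2}$.
\end{enumerate}
If $(a)$ fails, an open path avoiding $E_0$ goes from $B_{r+L}(x)$ to the complement of $B_{\lambda r}(x)$, and we use \eqref{eq:sigma}. Item $(b)$ follows from Lemma~\ref{lem:tail}, since $\mathcal E(B_s)\lesssim s^4$ and $\cC$ is dominated by a critical cluster. For $(c)$, let $S$ be the set of vertices of $B_{\lambda r}(x)$ with a neighbour in $\cC'$, so that $X\lesssim|\cC\cap S|$. If $\cC'$ satisfies $(b)$, then $\mathcal E(S)\lesssim\lambda\sum_ss^{8-d}\lesssim\lambda^2r$, where the sum runs over dyadic $s\lesssim\lambda r$ and we used $d\ge7$. As $S$ is independent of $\cC$, Lemma~\ref{lem:tail} gives $(c)$.

All the sums involved are polynomially bounded in $N$, so the exceptional event contributes a negligible amount. Under $(c)$, we have $(1-r^{-1/2})\varepsilon X\le1-(1-\varepsilon)^X\le\varepsilon X$. Hence, within the announced error, $F(x)$ equals
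\[
\varepsilon\,\mathbb E[X]=\varepsilon\sum\nolimits^*\mathbb E\big[\one\{u\in\cC\}\,\tau_{\Lambda\setminus\cC}(w,y)\big].
\]
Finally, under $(a)$ and $(b)$, \eqref{eq:via} shows that replacing $\cC$ by $\cC\cap B_\ell(u)$ changes the last two-point function by at most
\[
\sum_{a\in\cC\setminus B_\ell(u)}\tau(w,a)F(a)\lesssim\lambda\ell^{6-d}\max_{B_{2\lambda r}(x)}F\le\ell^{-1/2}\max_{B_{2\lambda r}(x)}F.\qedhere
\]
\end{proof}

\subsection{A kernel on points with obstacles}

A \emph{state} is a pair $s=(v,W)$ with $v\in\Z^d$ and $W\subset B_{2\ell}(v)$ a set of vertices. We extend $F=\tau_\Lambda(\cdot,y)$ to states by $F(v,W)=\tau_{\Lambda\setminus W}(v,y)\le F(v)$. Let $\Gamma(u)$ be the set of vertices of $B_\ell(u)$ that are connected to $u$ inside $B_\rho(u)$. For a function $\psi$ on states, define
\[
P_r\psi(v,W)=\varepsilon\sum_{(u,w):\,u\sim w}\mathbb E_r\big[\one\{v\connect{W^c}u\}\,\psi(w,\Gamma(u))\big],\qquad m_r(v,W)=\varepsilon\sum_u\sigma_{W^c}(v,u).
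\]
The kernel $P_r$ is non-negative, and $P_r1\asymp m_r\lesssim1$. The new obstacle $\Gamma(u)$ is a local function of the configuration which does not involve $(v,W)$. This will be used in Lemma~\ref{lem:harnack}.

\begin{Lem}\label{lem:inv}
Let $s=(v,W)$, $y\notin B_{2\lambda r}(v)$ and $M=\nu+\max_{B_{2\lambda r}(v)}F$.
\begin{enumerate}
\item[$(a)$] If $B_{2\lambda r}(v)\subset\Lambda$, then $|F(s)-P_rF(s)|\lesssim\ell^{-1/2}M$.
\item[$(b)$] In general, $F(s)\le P_rF(s)+C(\ell^{-1/2}+\kappa_\Lambda)M$. Here $\kappa_\Lambda$ is the sum of $\varepsilon\sigma(v,u)$ over those $u\in\Lambda\cap B_{\lambda r}(v)$ for which $B_\rho(u)\not\subset\Lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Lemma~\ref{lem:sprinkle} in $\Lambda\setminus W$, with $x=v$ and $E_0=\emptyset$. The resulting sum involves the obstacle $W\cup(\cC\cap B_\ell(u))$, which we replace by $\Gamma(u)$ in three steps.

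First, by \eqref{eq:via}, removing $W$ costs at most $\varepsilon M\sum_{a\in W}\sum_{u\sim w}\sigma(v,u)\tau(w,a)\lesssim\varepsilon\ell^dM$.

Second, the terms with $B_\rho(u)\not\subset\Lambda\setminus W$ contribute $O((\varepsilon\rho^2+\kappa_\Lambda)M)$, whichever obstacle is used.

Third, for the other $u\in\cC$ we have $\Gamma(u)\subset\cC\cap B_\ell(u)$. Suppose that some $a\in\cC\cap B_\ell(u)$ is not in $\Gamma(u)$. There are then a vertex $z$ and edge-disjoint open paths from $z$ to $v$, $u$ and $a$. One of the last two must visit a vertex $b\notin B_\rho(u)$. By BK, this has probability at most
\[
\sum_z\sigma(v,z)\sum_{b\notin B_\rho(u)}\tau(z,b)\big[\tau(b,u)\tau(z,a)+\tau(b,a)\tau(z,u)\big].
\]
We sum over $u$ with $a-u$ fixed. By translation invariance, the result is at most a constant times $r^2\sum_{b\notin B_\rho}\|b\|^{2-d}\|b\|^{4-d}\lesssim r^2\rho^{6-d}$. So this step costs $O(\ell^d\rho^{6-d}M)$.

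We have shown that, up to $O((\ell^{-1/2}+\kappa_\Lambda)M)$,
\[
F(s)=\varepsilon\sum\nolimits^*\mathbb E_r\big[\one\{v\connect{\Lambda\setminus W}u\}\,F(w,\Gamma(u))\big].
\]
The right-hand side is at most $P_rF(s)$, which gives $(b)$. In case $(a)$, $\kappa_\Lambda=0$ and the difference with $P_rF(s)$ is negligible by \eqref{eq:sigma}.
\end{proof}

We shall compare $F$ with the reference function
\[
g(v,W)=\frac1Z\sum_{y\in B_{N^2}(v)}\tau_{W^c}(v,y),\qquad Z=\sum_{y\in B_{N^2}}\tau(0,y)\asymp N^4.
\]
It is invariant under translations and lattice symmetries, and $0\le g\le1=g(v,\emptyset)$. Moreover, for every scale and every state,
\begin{equation}\label{eq:g}
|g-P_rg|\lesssim\ell^{-1/2}.
\end{equation}
To see this, sum Lemma~\ref{lem:inv}$(a)$, with $\Lambda=\Z^d$, over $y\in B_{N^2}(v)\setminus B_N(v)$. For $w\in B_N(v)$, replacing this set of $y$ by $B_{N^2}(w)$ changes the sum of $\tau_{W'^c}(w,y)$ by $O(N^3)=O(Z/N)$, for any obstacle $W'$. The points $w\notin B_N(v)$ contribute a negligible amount.

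The next lemma says that, after one step, the obstacle can be discarded at a constant multiplicative cost.

\begin{Lem}\label{lem:harnack}
For every $\eta>0$ there are $c_\eta>0$ and $k\ge1$ such that the following holds for $N$ large. For all scales $r,r'$, every state $s=(v,W)$ and every function $\psi$ with values in $[0,1]$,
\[
P_rP_{r'}\psi(s)\ge c_\eta\Big[\varepsilon\sum_u\sigma_{W^c}(v,u)\,P_{r'}\psi(u+k\e,\emptyset)-\eta\,m_r(s)-\frac C\ell\Big],
\]
where $\varepsilon$ and $\sigma$ refer to the scale $r$.
\end{Lem}

\begin{proof}
Let $\cC$ be the cluster of $v$ in $W^c$ under $\mathbb P_r$, and let $\eta'\in(0,1)$. Call $u$ \emph{good} if $u\in\cC\setminus B_{2\rho}(v)$ and $\sum_{a\in\cC}\tau(a,u+k\e)\le\eta'$. By the Markov and tree-graph inequalities,
\begin{align*}
\varepsilon\sum_u\mathbb P_r[u\in\cC,\ u\text{ not good}]&\le C\varepsilon\rho^2+\frac\varepsilon{\eta'}\sum_{b,u,a}\sigma_{W^c}(v,b)\tau(b,u)\tau(b,a)\tau(a,u+k\e)\\
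&\le\frac C\ell+\frac{\tau^{*3}(k\e)}{\eta'}\,m_r(s).
\end{align*}
We fix $k$ so that $\tau^{*3}(k\e)\le\eta'^2$.

Let $u$ be good and $z=u+k\e$. Then $z\notin\cC$, because $\eta'<1$. Let $u'$ be the last vertex of $\cC$ on the segment from $u$ to $z$, and put $w'=u'+\e$ and $W'=\Gamma(u')$. Since $B_\rho(u')$ does not meet $W$, we have $W'\subset\cC$. So the segment $I$ from $w'$ to $z$ avoids $W'$, and $\sum_{a\in W'}\tau(z,a)\le\eta'$. We claim that any state $(w',W')$ with these two properties satisfies
\begin{equation}\label{eq:free}
P_{r'}\psi(w',W')\ge(p_c/2)^k\big[P_{r'}\psi(z,\emptyset)-C\eta'\big].
\end{equation}
Indeed, \eqref{eq:via} gives $P_{r'}\psi(z,W')\ge P_{r'}\psi(z,\emptyset)-C\eta'$. In the sum defining $P_{r'}\psi(z,W')$, the vertices $u''\in B_{2\rho}(z)$ contribute $O(1/\ell)$. For any other $u''$, the set $\Gamma(u'')$ does not depend on the edges of $I$. Condition on all the other edges. The event $\{z\connect{W'^c}u''\}$ is increasing, and it implies $\{w'\connect{W'^c}u''\}$ when $I$ is open. As $p_{r'}\ge p_c/2$, \eqref{eq:free} follows.

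Each $u'$ comes from at most $k$ good vertices $u$. Therefore
\[
P_rP_{r'}\psi(s)\ge\frac{(p_c/2)^k}k\,\varepsilon\sum_u\mathbb P_r[u\text{ good}]\,\big[P_{r'}\psi(u+k\e,\emptyset)-C\eta'\big].
\]
Since $P_{r'}\psi\lesssim1$, the lemma follows on taking $\eta'$ to be a small multiple of $\eta$.
\end{proof}

Take $\psi=g$ and $\eta=1/4$ in the lemma. By \eqref{eq:g}, $P_rg(\cdot,\emptyset)\ge1/2$ and $P_rP_rg=g+O(\ell^{-1/2})$. This gives the first of the following bounds, and the second is immediate from \eqref{eq:g}:
\begin{equation}\label{eq:mg}
m_r\lesssim g+\ell^{-1/2},\qquad g\lesssim m_r+\ell^{-1/2}.
\end{equation}

\subsection{Loss of memory}

\begin{Prop}\label{prop:mix}
There is $\alpha_0>0$ such that the following holds. Let $N^{3/4}\le R\le N$, $B_R(x)\subset\Lambda$, $y\notin B_R(x)$, $F=\tau_\Lambda(\cdot,y)$ and $M=\nu+\max_{B_R(x)}F$. For every state $(v,W)$ with $v\in B_R(x)$,
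\[
|F(v,W)-g(v,W)F(x)|\lesssim\lambda^2M\Big(\frac{\|v-x\|+N^{2/3}}R\Big)^{\alpha_0}.
\]
\end{Prop}

\begin{proof}
We may take $x=0$. Let $J\ge4$ be a large constant, chosen below. For $J^2N^{1/2}\le t\le R/\lambda^2$, put $r=t/J$, $r_1=t/J^2$ and $T=P_{r_1}P_rP_r$. In Steps 1 and 2, the constants $c_1,c_2,C$ do not depend on $J$.

\medskip\noindent\emph{Step 1: propagation of positivity.} Let $\psi$ take values in $[0,4]$, and suppose that the average of $P_r\psi(z,\emptyset)$ over $z\in B_r$ is at least $1/2$. We claim that, for some $c_2\in(0,1)$,
\begin{equation}\label{eq:growth}
T\psi(s)\ge c_2\,g(s)-C/J-C\ell^{-1/2}\qquad\text{for }s=(v,W),\ \|v\|\le r_1.
\end{equation}
By \eqref{eq:sigma}, $\varepsilon\sigma(z',u)\gtrsim r^{-d}$ for $z',u\in B_{2r}$. So Lemma~\ref{lem:harnack}, with a small $\eta$, gives $P_rP_r\psi(z',\emptyset)\ge c_1>0$ for all $z'\in B_r$. We apply the lemma again, with scales $r_1$ and $r$, to the bounded function $P_r\psi$, with $\eta$ small compared with $c_1$. By \eqref{eq:sigma} at scale $r_1$, the vertices $u$ with $u+k\e\notin B_r$ contribute at most $Cr_1/r=C/J$ to $m_{r_1}(s)$. Hence $T\psi(s)\ge c\,m_{r_1}(s)-C/J-C/\ell$, and \eqref{eq:mg} gives \eqref{eq:growth}.

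\medskip\noindent\emph{Step 2: contraction.} Let $f(v,W)=\one\{v\in B_R\}F(v,W)/M\in[0,1]$. By Lemma~\ref{lem:inv}$(a)$, \eqref{eq:g}, \eqref{eq:mg} and \eqref{eq:sigma}, the states with $\|v\|\le r_1$ satisfy
\begin{equation}\label{eq:T}
|f-Tf|+|g-Tg|\le C\ell^{-1/2},\qquad T1\le C(g+\ell^{-1/2}).
\end{equation}
For a small $\xi\in(0,1)$, define
\[
\osc(t)=\inf_{\mu\in\R}\ \sup_{s=(v,W)}\frac{|f(s)-\mu g(s)|}{g(s)+\xi+\|v\|/t}.
\]
This is non-decreasing in $t$ and at most $1/\xi$. Take $\omega\in(\osc(t),2/\xi]$, and $\mu$ for which the supremum is at most $\omega$. The state $(0,\emptyset)$ shows that $|\mu|\le1+4/\xi$. We can write
\[
(f-\mu g)/\omega=\phi_1+\phi_2,\qquad|\phi_1|\le g+\xi,\qquad|\phi_2|\le\|v\|/t.
\]
The functions $g+\xi\pm\phi_1$ take values in $[0,4]$, and their sum is at least $2g$. Since $P_rg(\cdot,\emptyset)\ge1/2$, there is a sign $\iota$ such that $g+\xi+\iota\phi_1$ satisfies the hypothesis of Step 1. We also have $T(g+\xi-\iota\phi_1)\ge0$. Finally, $T|\phi_2|\le Cr/t=C/J$ when $\|v\|\le r_1$. Together with \eqref{eq:growth} and \eqref{eq:T}, this gives, for $\|v\|\le r_1$,
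\[
\Big|T(\phi_1+\phi_2)-\iota\frac{c_2}2g\Big|\le\Big(1-\frac{c_2}2+C\xi\Big)g+\frac CJ+C\ell^{-1/2}.
\]
We fix $\xi$ small, and then $J$ large, so that the right-hand side is at most $(1-c_2/4)(g+\xi)$. With $\mu'=\mu+\iota\omega c_2/2$, \eqref{eq:T} gives
\[
|f-\mu'g|\le(1-c_2/4)\,\omega\,(g+\xi)+O(\ell^{-1/2})\qquad\text{when }\|v\|\le r_1.
\]
When $\|v\|>r_1$, we simply have $|f-\mu'g|\le\omega(3+\|v\|/t)\le4\omega\|v\|/r_1$. Since $r_1/8=t/(8J^2)$, these two bounds show that
\[
\osc\big(t/(8J^2)\big)\le(1-c_2/4)\osc(t)+O(\ell^{-1/2}).
\]

\medskip\noindent\emph{Step 3: iteration.} Starting from $t=R/\lambda^2$, we obtain $\alpha_0>0$ such that $\osc(t)\lesssim(\lambda^2t/R)^{\alpha_0}+\ell^{-1/2}$ for $N^{2/3}\le t\le R/\lambda^2$. We may assume $\alpha_0\le1/(10d)$, so that the first term dominates. Take $t=\|v\|+N^{2/3}$. If $t>R/\lambda^2$, the proposition is trivial. Otherwise, applying the definition of $\osc(t)$ to the states $(v,W)$ and $(0,\emptyset)$ gives $|f(v,W)-g(v,W)f(0,\emptyset)|\lesssim\osc(t)$, as required.
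\end{proof}

The case $v=x$, $R=N^{3/4}$ reads as follows. For some $\delta>0$, if $B_{N^{3/4}}(w)\subset\Lambda\setminus\{y\}$, then
\begin{equation}\label{eq:factor}
|F(w,W)-g(w,W)F(w)|\lesssim N^{-\delta}\Big(\nu+\max_{B_{N^{3/4}}(w)}F\Big).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:dec}}]
Apply Lemma~\ref{lem:sprinkle} with $\Lambda=D$ and $E_0$ the set of edges meeting $B_r(x)$. Every $u$ in $\sum^*$ lies outside $B_r(x)$, so $\mathbb P[u\in\cC]\le\tau_D(x,u)\le M_x(r)$. Hence $\varepsilon\sum^*\mathbb P[u\in\cC]\lesssim\Sigma$. For $w\in D$, define
\[
Q(w)=\varepsilon\sum_u\mathbb E\big[\one\{u\in\cC\}\,g(w,\cC\cap B_\ell(u))\big],
\]
where the sum is over those $u$ for which $(u,w)$ appears in $\sum^*$. This does not depend on $y$, and $\sum_wQ(w)\lesssim\Sigma$. It remains to replace $F(w,W)$ by $g(w,W)F(w)$ in Lemma~\ref{lem:sprinkle}, where $W=\cC\cap B_\ell(u)$. If $\dd(w)>2N^{3/4}$, we use \eqref{eq:factor}. Otherwise, both quantities lie in $[0,F(w)]$, and the error is covered by the second maximum in the proposition.
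\end{proof}

\section{Proof of Proposition~\ref{prop:add}}\label{sec:add}

We keep the notation of Section~\ref{sec:dec}. The letter $\delta$ denotes a positive exponent that may decrease from line to line.

\subsection{Approximate harmonicity}

Fix $y\in D$ and let $F=\tau_D(\cdot,y)$. Fix a smooth function $\chi\ge0$ of integral one, supported in $B_1$ and positive on $B_{1/2}$. Given $N$ and a small $\kappa>0$, put $h=N^{1-\kappa}$ and
\[
\tilde F(z)=h^{-d}\sum_{x\in\Z^d}\chi\Big(\frac{z-x}h\Big)F(x),\qquad z\in\R^d.
\]
The weights in this sum add up to $1+O(1/h)$. By \eqref{star}, $\tilde F(z)\lesssim\|z-y\|^{2-d}$ outside $B_N(y)$.

\begin{Lem}\label{lem:pde}
One can fix $\kappa>0$ so that the following hold for $N$ large and $\|z-y\|\ge2N$.
\begin{enumerate}
\item[$(a)$] $\Delta\tilde F(z)\ge-CN^{-d-\kappa}$.
\item[$(b)$] If $\dd(z)\ge2h$, then $|\Delta\tilde F(z)|\lesssim N^{-d-\kappa}$.
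\item[$(c)$] If $z\in D$ and $\dd(z)\ge N$, then $|\tilde F(z)-F(z)|\lesssim N^{2-d-\delta}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $r\ge N^{9/10}$ be a scale, and set
\[
q(a)=\varepsilon\sum_{u\sim a}\mathbb E_r\big[\one\{0\connect{}u\}\,g(a,\Gamma(u))\big].
\]
This function is non-negative, invariant under lattice symmetries, and $O(\varepsilon\langle a\rangle^{2-d}e^{-c\|a\|/r})$. By \eqref{eq:g}, its total mass is $P_rg(0,\emptyset)=1+O(\ell^{-1/2})$. So its first moments vanish, and its matrix of second moments is $\varsigma^2\,\mathrm{Id}$. Moreover $\varsigma\asymp r$, because the mass of $q$ in $B_{\zeta r}$ is $O(\zeta^2)$ for fixed small $\zeta$.

We next bound the weight of the boundary layer. By Definition~\ref{def:dom}$(ii)$, each ball contains a ball of comparable radius that misses $\partial\Omega$. Repeated subdivision gives $\beta_0\in(0,1)$ such that a ball of radius $s\ge t\ge1$ contains $O(s^d(t/s)^{\beta_0})$ vertices within distance $t$ of $\partial\Omega$. Summing over dyadic $s$, we get, uniformly in $x$,
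\begin{equation}\label{eq:layer}
\varepsilon\sum_{w\in D:\ \dd(w)\le2N^{3/4}}\langle w-x\rangle^{2-d}e^{-c\|w-x\|/r}\lesssim(N^{3/4}/r)^{\beta_0}\le N^{-\beta_0/10}.
\end{equation}

Let $x\in\Z^d$ with $\|x-y\|\ge N$. In $P_rF(x,\emptyset)$, we replace $F(w,\Gamma(u))$ by $g(w,\Gamma(u))F(w)$. The terms with $w\notin D$ vanish, and those with $w\notin B_{2\lambda r}(x)$ are negligible. Those with $\dd(w)\le2N^{3/4}$ are controlled by \eqref{eq:layer}, and the rest by \eqref{eq:factor}. The bound \eqref{eq:layer} also controls $\kappa_D$ in Lemma~\ref{lem:inv}. That lemma therefore gives an exponent $\delta_3>0$, independent of $r$, such that
\begin{equation}\label{eq:mvp}
\sum_aq(a)\big(F(x+a)-F(x)\big)\ge-CN^{2-d-\delta_3}.
\end{equation}
If in addition $B_{2\lambda r}(x)\subset D$, the left-hand side is $O(N^{2-d-\delta_3})$ in absolute value.

Choose $\kappa=\min(\delta_3/9,1/40)$ and $r=N^{1-4\kappa}$. Averaging over $x$, we see that \eqref{eq:mvp} holds for $\tilde F$ at $z$, and that it is two-sided if $\dd(z)\ge2h$. The third derivatives of $\tilde F$ are $O(N^{2-d}h^{-3})$ on $B_{N/2}(z)$, and larger steps $a$ are negligible. Taylor's formula gives
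\[
\sum_aq(a)\big(\tilde F(z+a)-\tilde F(z)\big)=\frac{\varsigma^2}2\Delta\tilde F(z)+O\big(N^{2-d}r^3h^{-3}\big).
\]
Since $N^{-\delta_3}r^{-2}+rh^{-3}\le2N^{-2-\kappa}$, this proves $(a)$ and $(b)$. Item $(c)$ follows from Proposition~\ref{prop:mix}, with centre $z$, $R=N/2$, $W=\emptyset$ and $v\in B_h(z)$.
\end{proof}

Below we use the maximum principle in the following form. If $U\subset B_t(y)$ is open, $u$ is smooth in $U$ and continuous on $\bar U$, and $H\ge0$ is harmonic near $\bar U$, then
\begin{equation}\label{eq:max}
|u|\le H\text{ on }\partial U\quad\Longrightarrow\quad|u|\le H+t^2\sup_U|\Delta u|\text{ in }U.
\end{equation}

\subsection{The whole space, and decay at the boundary}

\begin{Lem}\label{lem:full}
There is $A>0$ such that $\tau(0,x)=A\|x\|^{2-d}(1+O(\|x\|^{-\delta}))$ for $x\ne0$.
\end{Lem}

\begin{proof}
Take $\Omega=\R^d$ and $y=0$. Let $n$ be large and $N=n^{1-\beta}$, with $\beta>0$ small. Let $H$ be the harmonic function outside $B_{2N}$ that equals $\tilde F$ on $\partial B_{2N}$ and vanishes at infinity. The exterior Poisson formula gives $H(z)=a_n\|z\|^{2-d}(1+O(N/\|z\|))$ for $\|z\|\ge4N$, where $0\le a_n\lesssim1$. By Lemma~\ref{lem:pde}$(b)$ and \eqref{eq:max}, in the annulus $2N<\|z\|<n^{1+\beta}$,
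\[
|\tilde F-H|\lesssim n^{(1+\beta)(2-d)}+n^{2+2\beta}N^{-d-\kappa}.
\]
If $\beta$ is small enough, this and Lemma~\ref{lem:pde}$(c)$ give $\tau(0,x)=(a_n+O(n^{-\beta}))\|x\|^{2-d}$ for $n\le\|x\|\le4n$. In particular $|a_{2n}-a_n|\lesssim n^{-\beta}$. So $a_{2^j}=A+O(2^{-j\beta})$ for some $A$, which is positive by \eqref{star}.
\end{proof}

\begin{Lem}\label{lem:decay}
If $x,y\in D$ and $n=\|x-y\|>0$, then $\tau_D(x,y)\lesssim n^{2-d}\big((\dd(x)/n)^\delta+n^{-\delta}\big)$.
\end{Lem}

\begin{proof}
Let $N=n/4$ and $t=\dd(x)+3\lambda h$. By \eqref{star}, we may assume that $N$ is large and $t\le N/4$. By Lemma~\ref{lem:pde}$(a)$, the function
\[
u(z)=\big(\tilde F(z)+CN^{-d-\kappa}(\|z-x\|^2-N^2)\big)_+
\]
is subharmonic in $B_N(x)$, and $u\le\tilde F\lesssim N^{2-d}$ there. Now $\tilde F$ vanishes at distance more than $h$ from $\Omega$. So, for $t\le s\le N/4$, Definition~\ref{def:dom}$(ii)$ provides a ball of radius $s/(2K)$ inside $B_{2s}(x)$ on which $u=0$. The mean value inequality on balls of radius $3s$ gives $\sup_{B_s(x)}u\le(1-c)\sup_{B_{4s}(x)}u$. Iterating, we get
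\[
\sup_{B_t(x)}\tilde F\lesssim\xi N^{2-d},\qquad\text{where }\xi=(t/N)^\delta+N^{-\kappa}.
\]

To return to $F$, we apply Lemma~\ref{lem:sprinkle} at scale $h$, with $E_0=\emptyset$. With \eqref{eq:sigma}, it gives
\[
F(x)\lesssim h^{-2}\sum_{w\in B_{2\lambda h}(x)}\langle w-x\rangle^{2-d}e^{-c\|w-x\|/h}F(w)+\ell^{-1/2}N^{2-d}.
\]
Let $\zeta=\xi^{1/d}$. The terms with $\|w-x\|\le\zeta h$ contribute $O(\zeta^2N^{2-d})$. For the others, we bound $\langle w-x\rangle^{2-d}$ by $(\zeta h)^{2-d}$, cover $B_{2\lambda h}(x)$ by balls of radius $h/2$ with bounded overlap, and use $\sum_{B_{h/2}(z)}F\lesssim h^d\tilde F(z)$. They contribute $O(\zeta^{2-d}\xi N^{2-d})$. Hence $F(x)\lesssim(\xi^{2/d}+\ell^{-1/2})N^{2-d}$, which proves the lemma.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:add}}]
By Lemma~\ref{lem:full}, we may assume $\Omega\ne\R^d$. We may also assume that $n=\|x-y\|$ is large. Let $\beta>0$ be small; the exponent $\delta$ below does not depend on it. If $\min(\dd(x),\dd(y))\le n^{1-\beta}$, then $\tau_D(x,y)$ and $G(x,y)$ are both $O(n^{2-d-\delta\beta})$, by Lemma~\ref{lem:decay} and \eqref{eq:Gfacts}.

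Suppose now that $\dd(x),\dd(y)>n^{1-\beta}$. Take $N=n^{1-2\beta}$ and
\[
U=\{z\in\Omega:\ 2N<\|z-y\|<n^{1+\beta},\ \dd(z)>2h\},\qquad u=\tilde F-AG(\cdot,y).
\]
Then $x\in U$, and $|\Delta u|\lesssim N^{-d-\kappa}$ in $U$ by Lemma~\ref{lem:pde}$(b)$. We bound $u$ on the three parts of $\partial U$.

On the outer sphere, $|u|\lesssim n^{(1+\beta)(2-d)}$. Where $\dd(z)=2h$, Lemma~\ref{lem:decay} and \eqref{eq:Gfacts} give $|u|\lesssim N^{2-d-\delta}$.

For the inner sphere, let $S=B_{\dd(y)/2}(y)\subset D$ and let $x'$ be a vertex of $B_{3N}(y)$. We split a path from $y$ to $x'$ at its first exit from $S$. By BK and the bound on $\varphi_{p_c}$ in Proposition~\ref{prop:input},
\[
0\le\tau(x',y)-\tau_D(x',y)\le\varphi_{p_c}(S-y)\max_{w\notin S}\tau(w,x')\lesssim\dd(y)^{2-d}\le n^{-\beta}N^{2-d}.
\]
Likewise, $0\le\|z-y\|^{2-d}-G(z,y)\le\dd(y)^{2-d}$ by the maximum principle. With Lemma~\ref{lem:full}, we deduce that $|u(z)|\lesssim(n^{-\beta}+N^{-\delta})\|z-y\|^{2-d}$ when $\|z-y\|=2N$.

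We apply \eqref{eq:max}, with $H$ a multiple of $\|z-y\|^{2-d}$ plus a constant, and obtain
\[
|u(x)|\lesssim(n^{-\beta}+N^{-\delta})n^{2-d}+n^{(1+\beta)(2-d)}+N^{2-d-\delta}+n^{2+2\beta}N^{-d-\kappa}.
\]
For $\beta$ small enough, the right-hand side is $O(n^{2-d-\beta})$. Since $\dd(x)\ge N$, Lemma~\ref{lem:pde}$(c)$ lets us replace $\tilde F(x)$ by $F(x)$ at the cost of a further $O(N^{2-d-\delta})$. This completes the proof.
\end{proof}

\end{document}
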